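\documentclass[12pt,notitlepage]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{main}{Main Theorem}
\newtheorem{thm}[main]{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{conj}{Conjecture}
\newtheorem*{dprm}{The DPRM Theorem}
\newtheorem*{quat}{The Quaternion Criterion}
\newtheorem*{esm}{The Effective Siegel--Mordell Theorem}
\newtheorem*{green}{Greenberg's Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bQ}{\overline{\Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\htp}{\mathcal{HTP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ord}{\mathrm{ord}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[Integral Points on Cubic Surfaces]{Uncomputably Large Integral Points on
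Cubic Surfaces over Polynomial Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hilbert's Tenth Problem over $\Z[t]$, over $\C[t]$, and over
every other polynomial ring of characteristic zero is undecidable for a single
{\bf cubic} equation in {\bf three} unknowns. In fact, every recursively
enumerable set of integers is represented by such an equation. Over $\C[t]$
neither number can be lowered: equations of degree $\delta$ in $n$ unknowns are
decidable exactly when $n\leq 2$ or $\delta\leq 2$. This proves the function
field form of the conjecture that undecidability begins with surfaces. It also
shows that the smallest integral point of a cubic surface over $\C[t]$ can be
uncomputably large. The proof stores arbitrarily many integers in the Taylor
expansion of one automorphism of a Markoff surface. The three-unknown problem
over $\Z$ itself remains open.
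\end{abstract}

\maketitle

\section{Introduction}

We determine where Hilbert's Tenth Problem becomes undecidable over the
polynomial ring $\C[t]$. Integral points can be detected on all plane curves
and on all quadrics, but not on cubic surfaces. The negative half of this
statement holds over $\Z[t]$ as well, and over $R[t]$ for every integral domain
$R$ of characteristic zero.

For a ring or semiring $A$, let $\boldsymbol{\htp_A(n)}$ be the following
problem.
\begin{center}
{\bf ``Given a polynomial in $\boldsymbol n$ unknowns, does it vanish somewhere on
$\boldsymbol{A^n}$?''}
\end{center}
We write $\boldsymbol{\htp_A(n,\delta)}$ for its restriction to polynomials of
total degree at most $\delta$ in the unknowns. When $A=R[t]$, the coefficients
are taken from $\Z[t]$. When $A=\C[t]$, we also allow coefficients from
$\bQ[t]$.

Baker, Matiyasevich and Robinson expected $\htp_\N(3)$ to be undecidable (see
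\cite{mr75} and \cite[Section 1]{sun21}). Rojas \cite{rojas} related this
problem to height bounds on curves, and conjectured that two unknowns are
decidable and three are not. For half a century the record was Matiyasevich's
nine natural number unknowns \cite{jones82}. Over $\Z$, Sun obtained eleven
unknowns \cite{sun21} and recently nine \cite{sun26a}. Sun and Xie have since
obtained five, as reported in \cite[Section 1]{sun26b}. The degrees in such
results are large. At the other extreme, quartic equations are undecidable,
and $47$ natural number unknowns suffice for them \cite{sun26a}. Cubic
equations over $\Z$ are a well-known open case.

Denef \cite{denef} proved that Hilbert's Tenth Problem is undecidable over
$R[t]$ for every integral domain $R$ of characteristic zero. An equation with
integer coefficients is solvable in $\Z[t]$ iff it is solvable in $\Z$, so the
bound of five unknowns carries over to $\Z[t]$. We know of no smaller bound for
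any of these rings. Our first result lowers the number of unknowns and the
degree to three simultaneously.

\begin{main}
Let $W\subseteq\Z$ be recursively enumerable. There is a polynomial
$F\in\Z[t][w,u_1,u_2,u_3]$, of total degree three in $w,u_1,u_2,u_3$, such that
the following are equivalent for each $w\in\Z$:
\begin{enumerate}
\item $w\in W$.
\item $F(w,u_1,u_2,u_3)=0$ has a solution in $\Z[t]^3$.
\item $F(w,u_1,u_2,u_3)=0$ has a solution in $k[t]^3$ for some field $k$ of
characteristic zero.
\end{enumerate}
Hence $\htp_{R[t]}(3,3)$ is {\bf undecidable} for every integral domain $R$ of
characteristic zero.
\end{main}

The surfaces $F(w,\cdot)=0$ that we construct are all affinely equivalent, over
$\Q(t)$, to {\bf one} smooth cubic surface. Only the integral model varies with
$w$. Our second result says that, over $\C[t]$, nothing simpler is undecidable.

\begin{main}
$\htp_{\C[t]}(n,\delta)$ is decidable iff $n\leq2$ or $\delta\leq2$. The
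algorithms are uniform in $\delta$ when $n\leq 2$, and in $n$ when
$\delta\leq2$.
\end{main}

\noindent
The decidable half is assembled from classical tools. We include its proof to
make the boundary exact.

Whether an equation has a solution in $\C[t]$ of degree below a given bound is
decidable, by the Nullstellensatz. Taking $W$ non-recursive therefore gives the
phenomenon of the title.

\begin{cor}
There is a polynomial $F$ as in Main Theorem 1 with the following property. No
computable function $\beta:\Z\to\N$ is such that $F(w,\cdot)=0$, whenever it is
solvable in $\C[t]^3$, has a solution of degree at most $\beta(w)$.
\end{cor}

Main Theorem 1 has two further readings. No algorithm decides whether a
morphism from an affine threefold over $\bQ$ to the affine line has a section.
Also, no algorithm decides whether an ordinary Diophantine equation
$F(t,u_1,u_2,u_3)=0$ has a parametric solution with $u_1,u_2,u_3\in\Z[t]$.

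\begin{rem}
We do {\bf not} settle $\htp_\N(3)$ or $\htp_\Z(3)$. Section 7 identifies the
step of our argument that needs the variable $t$.
\end{rem}

Denef's proof reads one integer off a solution of a Pell equation, by
evaluating that solution at a special value of $t$. We keep this idea, but
replace the cyclic group of the Pell conic by the following much larger group.

\begin{dfn}
Let $\Gamma$ be the group of automorphisms of affine $3$-space generated by the
involutions
\[ s_1=(YZ-X,-Y,-Z),\quad s_2=(-X,XZ-Y,-Z),\quad s_3=(-X,-Y,XY-Z). \]
They preserve $X^2+Y^2+Z^2-XYZ$. For $m\geq1$, let $\Gamma_m$ consist of the
$\gamma\in\Gamma$ such that $\gamma-\mathrm{id}$ has only terms of degree at
least $m+1$. Thus $\Gamma_1$ consists of the words of even length. For
$\gamma\in\Gamma_m$, let $\gamma^{[m]}$ be the part of $\gamma$ of degree
$m+1$, viewed as a vector field.

Let $\cF_d$ be the space of forms of degree $d$ in $\Q[a,b,c]$. For
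$g\in\cF_d$ put $H_g:=XYZ\,g(X^2,Y^2,Z^2)$. For any polynomial $H$ put
$LH:=(X,Y,Z)\times\nabla H$.
\end{dfn}

The next theorem says that, up to scale, an element of $\Gamma$ can store an
arbitrary ternary form.

\begin{thm}
\label{thm:lead}
Let $d\geq0$ and $m=2d+2$. There is a lattice $\Lambda_d$ of full rank in
$\cF_d$ such that
$\{\gamma^{[m]} \mid \gamma\in\Gamma_m\}=\{LH_g\mid g\in\Lambda_d\}$.
\end{thm}

Our surface is a twisted Markoff surface. Its polynomial points in a suitable
congruence class form one orbit of $\Gamma_m$, so each of them determines a
form $g\in\Lambda_d$. Further {\bf linear} congruences on the point impose
linear equations on $g$. Because the surface is curved, they can also impose
quadratic equations. A set defined by linear congruences is a coset of a free
module of rank three, so imposing them adds no unknown and does not raise the
degree.

Several ingredients have precedents. The descent in section 2 is Markoff's
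\cite{markoff}; see \cite{ckv} for a version over polynomial rings. The link
between these automorphisms and Hamiltonian flows comes from Goldman's work
\cite{goldman}. Iterated commutators near the origin appear in the dynamical
work of Rebelo and Roeder \cite{rr}. Clearing denominators with ternary
quadratic forms, as in lemma \ref{lemma:normal}, is Julia Robinson's method
\cite{robinson}.

Section 2 describes the surfaces, and section 3 proves theorem \ref{thm:lead}.
Section 4 encodes equations in ternary forms. Main Theorems 1 and 2 are proved
in sections 5 and 6.

\subsection{Results We Quote}
Main Theorem 1 uses only the first two of the following results.

\begin{dprm} \cite{mat}
For each recursively enumerable $W\subseteq\Z$ there is a
$P\in\Z[w,z_1,\ldots,z_l]$ such that $w\in W$ iff $P(w,z)=0$ for some
$z\in\Z^l$.
\end{dprm}

\begin{quat} \cite[Chapter 14]{voight}
Let $e_1>1$ be a product of an even number of distinct primes. There are nonzero
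integers $e_2,e_3$ such that the quaternion algebra $(e_2,e_3)_\Q$ ramifies
exactly at these primes. A nonzero rational number is then represented over
$\Q$ by $e_2x^2+e_3y^2-e_2e_3z^2$ iff it is a non-square in $\Q_\ell$ for every
prime $\ell\mid e_1$.
\end{quat}

\begin{esm}
Let $F\in\bQ[t][x,y]$ be absolutely irreducible over $\bQ(t)$. Suppose the
smooth projective model of $F=0$ has genus $\mathfrak g$ and has $n_\infty$
geometric points at infinity, with $2\mathfrak g-2+n_\infty>0$. Then one can
compute from $F$ a bound for the degrees of all solutions in $\bQ[t]^2$.
\end{esm}

\noindent
See \cite{mason} for $\mathfrak g\leq1$. For $\mathfrak g\geq2$ see
\cite{ev,vojta}; the isotrivial case follows from the Riemann--Hurwitz formula.

\begin{green} \cite{greenberg}
Let $k$ be a field of characteristic zero. A polynomial equation over
$k[[\tau]]$ that is solvable modulo every power of $\tau$ is solvable in
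$k[[\tau]]$.
\end{green}

\section{Geometric Background}

Let $k$ be a field of characteristic zero. Let $p,q,r,f\in k[t]$ be nonzero,
with $f$ nonconstant. We work with the cubic surface
\[ \cS:\quad px^2+qy^2+rz^2-fpqr\,xyz=p+q+r-fpqr, \]
which contains the point $o:=(1,1,1)$. The substitution
\begin{equation}
\label{eq:twist}
(X,Y,Z)=f\sqrt p\sqrt q\sqrt r\,\bigl(\sqrt p\,x,\ \sqrt q\,y,\ \sqrt r\,z\bigr)
\end{equation}
identifies $\cS$ with a level set of $X^2+Y^2+Z^2-XYZ$. The level is neither
$0$ nor $4$, so $\cS$ is smooth over $k(t)$. The substitution also transports
the action of $\Gamma$ to $\cS$. Explicitly,
\[ s_1(x,y,z)=(fqr\,yz-x,\,-y,\,-z), \]
and similarly for $s_2$ and $s_3$. So $\Gamma$ acts on $\cS(k[t])$, and each
$s_i$ acts modulo $f$ as $-\mathrm{id}$.

\begin{lemma}
\label{lemma:descent}
The points of $\cS(k[t])$ congruent to $o$ modulo $f$ are exactly the points
$\gamma(o)$ with $\gamma\in\Gamma_1$.
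\end{lemma}

\begin{proof}
The points $\gamma(o)$ are clearly congruent to $o$. Conversely, take a point
congruent to $o$. Every point of its $\Gamma$-orbit is congruent to $\pm o$,
and so has nonzero coordinates. Choose $(x,y,z)$ in the orbit with $\deg(xyz)$
minimal. By symmetry, assume that $px^2$ has the largest degree among $px^2$,
$qy^2$, $rz^2$.

Put $x':=fqr\,yz-x$. By minimality $\deg x'\geq\deg x$, so
$\deg x'\geq\deg(x+x')=\deg(fqr\,yz)$. Hence the left side of the identity
\[ pxx'=qy^2+rz^2-(p+q+r)+fpqr \]
has degree at least $\deg(fpqr\,xyz)$. On the right,
\[ \deg(qy^2)\leq\tfrac12\bigl(\deg(px^2)+\deg(qy^2)\bigr)\leq\deg(pqr\,xyz). \]
The same bound holds for $rz^2$ and for $p+q+r$. Since $\deg f>0$, we must have
$\deg(fpqr)\geq\deg(fpqr\,xyz)$.

So $x,y,z$ are constants, and $(x,y,z)=\pm o$. The point $-o$ is not on $\cS$.
Our original point is therefore $\gamma(o)$ for some $\gamma\in\Gamma$, and
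reduction modulo $f$ shows that $\gamma$ has even length.
\end{proof}

For $g\in\cF_d$, direct differentiation gives
$LH_g=(X\alpha_1,Y\alpha_2,Z\alpha_3)$, where the $\alpha_i$ are forms of degree
$d+1$ evaluated at $(a,b,c)=(X^2,Y^2,Z^2)$. To describe them, put
\[ \pi:=abc,\quad \partial_1:=\partial_a-\partial_c,\quad
\partial_2:=\partial_b-\partial_c,\quad
D_ig:=2\pi\,\partial_ig+(\partial_i\pi)g. \]
Then $\alpha_g:=(\alpha_1,\alpha_2,\alpha_3)$ is determined by
\begin{equation}
\label{eq:alpha}
a\alpha_1=-D_2g,\qquad b\alpha_2=D_1g,\qquad c\alpha_3=D_2g-D_1g.
\end{equation}

\begin{lemma}
\label{lemma:read}
Let $m=2d+2$ and $h:=(f^2pqr)^{d+1}$. Suppose that
\begin{equation}
\label{eq:degs}
\deg p>0,\quad \deg q>2m\deg p,\quad \deg r>2m\deg q,\quad \deg f>2m\deg r.
\end{equation}
Then the points of $\cS$ of the form $o+hU$, with $U\in k[t]^3$, are exactly
the points $\gamma(o)$ with $\gamma\in\Gamma_m$. If $o+hU=\gamma(o)$ and
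$\gamma^{[m]}=LH_g$, then
\[ U\equiv\alpha_g(p,q,r)\pmod f. \]
\end{lemma}

\begin{proof}
Each $\gamma\in\Gamma_1$ commutes with the changes of sign of two coordinates.
So the part of degree $j+1$ of its first coordinate is $X\,A_j(X^2,Y^2,Z^2)$ if
$j$ is even, and $YZ\,A_j(X^2,Y^2,Z^2)$ if $j$ is odd. Here $A_j$ is an integer
form of degree $\lfloor j/2\rfloor$. By \eqref{eq:twist}, the first coordinate
of $\gamma(o)$ is
\[ 1+\sum_{j\geq2\text{ even}}(f^2pqr)^{j/2}A_j(p,q,r)
+\sum_{j\text{ odd}}fqr\,(f^2pqr)^{(j-1)/2}A_j(p,q,r). \]
The other two coordinates are similar. If $\gamma\in\Gamma_m$, this formula
shows that $\gamma(o)=o+hU$ with $U\in k[t]^3$, and gives the stated
congruence.

Conversely, suppose that $o+hU\in\cS$. By lemma \ref{lemma:descent} this point
is $\gamma(o)$ for some $\gamma\in\Gamma_1$. Suppose $\gamma\notin\Gamma_m$, and
let $j<m$ be minimal such that $A_j\neq0$ in some coordinate. The term with
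index $j$ is $f^j$ times a nonzero form of degree $2j$ evaluated at $(p,q,r)$.
Since $f^m\mid h$, that value is divisible by $f$. By \eqref{eq:degs}, distinct
monomials of degree $2j$ in $p,q,r$ have distinct degrees in $t$, all less than
$\deg f$. So the value is nonzero and has degree less than $\deg f$, a
contradiction.
\end{proof}

Next we record what the values of $\alpha_g$ reveal about $g$. We identify
$\cF_d$ with the polynomials of degree at most $d$ in $a,b$, by setting
$c=1-a-b$. Then $\partial_1,\partial_2$ become the usual partial derivatives.
Throughout, we write
\[ G(s):=g(1,s,-1-s),\qquad \kappa(s):=\pi(1,s,-1-s)=-s(1+s). \]
So $G(s)$ is the part of degree $d$ of the polynomial $g(a,b)$, evaluated at
$(1,s)$. By a {\bf line of slope $\boldsymbol s$} we mean a map
\[ \ell(\theta)=\bigl(a_0+\theta,\ b_0+s\theta,\ 1-a_0-b_0-(1+s)\theta\bigr) \]
with $a_0,b_0,s\in\Q$.

\begin{lemma}
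\label{lemma:values}
\mbox{}
\begin{enumerate}
\item Let $\ell$ be a line of slope $s>0$, and let $\psi\in\Q[\theta]$ have
degree exactly $d$. There is a nonzero $\varphi\in\Q[\theta]$ such that, for all
$g\in\cF_d$,
\[ g\circ\ell\in\Q\psi\iff \varphi\mid(b\alpha_2-sa\alpha_1)\circ\ell. \]
\item At the point $(a,b,c)=(1,s,-1-s)$ we have, identically in $s$,
\begin{gather*}
b\alpha_2-sa\alpha_1=(2d+3)\kappa G,\qquad -a\alpha_1=2\kappa G'+\kappa'G,\\
a\alpha_1^2+b\alpha_2^2+c\alpha_3^2=-(2d+3)^2\kappa G^2.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\pi_\ell:=\pi\circ\ell$, a cubic with leading coefficient
$\kappa(s)\neq0$. The operator $D_\ell\chi:=2\pi_\ell\chi'+\pi_\ell'\chi$ raises
the degree of each nonzero polynomial by exactly two. In particular it is
injective. By \eqref{eq:alpha},
$(b\alpha_2-sa\alpha_1)\circ\ell=D_\ell(g\circ\ell)$, which has degree at most
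$d+2$. So $\varphi:=D_\ell\psi$ works.

(2) On the plane $a+b+c=0$, the operator $a\partial_1+b\partial_2$ is the Euler
operator. Hence $aD_1g+bD_2g=(2d+3)\pi g$ there, which is the first identity.
The second holds because $\partial_2$ acts as $d/ds$. Finally, $c=-a-b$ gives
\begin{align*}
\pi(a\alpha_1^2+b\alpha_2^2+c\alpha_3^2)
&=bc(D_2g)^2+ac(D_1g)^2+ab(D_2g-D_1g)^2\\
&=-(aD_1g+bD_2g)^2,
\end{align*}
and the third identity follows.
\end{proof}

\section{The Proof of Theorem \ref{thm:lead}}

The map $\gamma\mapsto\gamma^{[m]}$ is a homomorphism from $\Gamma_m$ to the
vector fields of degree $m+1$ with integer coefficients. Its image is thus a
finitely generated abelian group. The map $g\mapsto LH_g$ is injective, since a
form of odd degree that is constant on spheres is zero. So it suffices to show
that the $\Q$-span of the image is $\{LH_g\mid g\in\cF_d\}$.

\medskip\noindent
{\bf Step I: Every $\boldsymbol{\gamma^{[m]}}$ has the form $\boldsymbol{LH_g}$.}
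Let $\xi:=\gamma^{[m]}$. Since $\gamma$ has Jacobian $1$, the field $\xi$ has
divergence zero. Since $\gamma$ preserves $X^2+Y^2+Z^2-XYZ$, the field $\xi$ is
tangent to the spheres centered at the origin.

Write $L=(L_1,L_2,L_3)$. The operator $\sum L_i^2$ is the spherical Laplacian.
On forms of degree $m+1$ its eigenvalues are $-l(l+1)$ with
$l=m+1,m-1,\ldots,1$, so it is invertible there. Let $H$ be the unique rational
form of degree $m+1$ with $\sum L_i^2H=\sum L_i\xi_i$.

The field $\xi-LH$ is tangent to the real unit sphere and has divergence zero
on it. Its curl on the sphere is $\sum L_i(\xi_i-L_iH)=0$. The sphere carries no
nonzero harmonic $1$-form, so $\xi=LH$ on the sphere, and hence everywhere by
homogeneity.

The field $\xi$ is invariant under changes of sign of two coordinates. These
are rotations, so by uniqueness $H$ is invariant too. An invariant form of odd
degree $2d+3$ is $H_g$ for some $g\in\cF_d$.

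\medskip\noindent
{\bf Step II: Every $\boldsymbol{LH_g}$ lies in the span.}
We have $(s_1s_2)^{[1]}=(YZ,-XZ,0)=\frac12L(Z^2)$. By symmetry,
$\frac12L(X^2)$ and $\frac12L(Y^2)$ also arise from $\Gamma_1$. For
$\gamma\in\Gamma_i$ and $\gamma'\in\Gamma_j$, Taylor expansion shows that their
commutator lies in $\Gamma_{i+j}$. Its part of degree $i+j+1$ is, up to sign,
the Lie bracket of $\gamma^{[i]}$ and $\gamma'^{[j]}$. Moreover
$[LH,LH']=\pm L\{H,H'\}$, where $\{H,H'\}:=LH\cdot\nabla H'$ is the usual
Poisson bracket. So it suffices to show that the iterated brackets of length
$2d+2$ in $X^2$ and $Y^2$ span $\{H_g\mid g\in\cF_d\}$.

For $d=0$ this holds because $\{X^2,Y^2\}=4XYZ$. On functions of
$(a,b,c)=(X^2,Y^2,Z^2)$, bracketing with $X^2$ or $Y^2$ acts as
$4\sqrt\pi\,\partial_2$ or $-4\sqrt\pi\,\partial_1$, where $\sqrt\pi=XYZ$. Two
successive brackets therefore send $H_g=\sqrt\pi\,g$ to a nonzero multiple of
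$H_{\partial_iD_jg}$, and all pairs $i,j\in\{1,2\}$ occur. By induction, it
remains to prove that
\[ \mathcal A_d:=\mathrm{span}\{\partial_iD_jg\mid g\in\cF_d,\ i,j\in\{1,2\}\} \]
equals $\cF_{d+1}$. We set $c=1-a-b$, so that $\cF_{d-1}\subset\cF_d$ and
$\pi=ab-a^2b-ab^2$.

The space $\mathcal A_0$ is spanned by the second derivatives of $\pi$. These
are $-2b$, $-2a$ and $1-2a-2b$, so $\mathcal A_0=\cF_1$. Now let $d\geq1$. By
induction $\mathcal A_d\supseteq\mathcal A_{d-1}=\cF_d$. So we need only obtain
every binary form of degree $d+1$ as a top-degree part.

Let $\pi_0:=-ab(a+b)$ be the cubic part of $\pi$. Let $T$ be the space of parts
of degree $d+2$ of the polynomials $D_1g+D_2g'$, with $g,g'\in\cF_d$. If $\chi$
is a binary form of degree $d-1$, the top part of $D_1(a\chi)+D_2(b\chi)$ is
$(2d+5)\pi_0\chi$. So $T$ contains every multiple of $\pi_0$ of degree $d+2$.
Hence $T$ also contains $(\partial_1\pi_0)g+(\partial_2\pi_0)g'$ for all binary
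forms $g,g'$ of degree $d$.

The quadratic forms $\partial_1\pi_0=-b(2a+b)$ and $\partial_2\pi_0=-a(a+2b)$
are coprime, so they generate all binary forms of degree at least three. Thus
$T$ is the space of all binary forms of degree $d+2$. Applying $\partial_1$ and
$\partial_2$ gives all binary forms of degree $d+1$. \qed

\section{Encoding Equations in Ternary Forms}

We will know the lattice $\Lambda_d$ only up to finite index. So we first need
a normal form for Diophantine equations that tolerates bounded denominators.

\begin{lemma}
\label{lemma:normal}
Let $W\subseteq\Z$ be recursively enumerable. There are $\nu\geq5$ and a linear
subspace $V\subseteq\Q^{2\nu}$, with coordinates $(v_i,v_i')_{1\leq i\leq\nu}$,
having the following property. For every $N\geq1$ there are integers
$e_1,e_2,e_3$ such that the system
\begin{equation}
\label{eq:system}
\begin{gathered}
(v_i,v'_i)_i\in V,\qquad (v_1,\ldots,v_5)=(w,1,e_1,e_2,e_3),\\
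v_i'=v_i^2\quad(6\leq i\leq\nu)
\end{gathered}
\end{equation}
has a solution in $\Z$ if $w\in W$, and has no solution in $\frac1N\Z$ if
$w\in\Z\setminus W$.
\end{lemma}

\noindent
The point is that $V$ does not depend on $N$.

\begin{proof}
Take $P(w,z_1,\ldots,z_l)$ from the DPRM Theorem. To the equation $P=0$ add,
for each unknown $z=z_j$, the equation
\begin{equation}
\label{eq:rob}
\bigl(e_1^3+(e_1z)^6\bigr)\bigl(1+y_1^2+y_2^2+y_3^2+y_4^2\bigr)^2
=e_2y_5^2+e_3y_6^2-e_2e_3y_7^2
\end{equation}
in seven new unknowns. Regard $w,1,e_1,e_2,e_3$ as five parameters. Introduce a
new unknown for each intermediate sum and product, and use
$2xy=(x+y)^2-x^2-y^2$. After copying variables where necessary, we obtain a
system of the form \eqref{eq:system}. The new unknowns are integers whenever
the old ones are.

Given $N$, let $e_1>1$ be a product of an even number of distinct primes,
including all the primes dividing $N$. Choose $e_2,e_3$ by the Quaternion
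Criterion. Let $\ell$ be a prime dividing $e_1$, let $z\in\Q$, and consider the
positive number $e_1^3+(e_1z)^6$. If $z\in\Z_\ell$, it has $\ell$-adic valuation
$3$, so it is not a square in $\Q_\ell$. Otherwise it lies in
$(e_1z)^6(1+\ell^3\Z_\ell)$, so it is a square, even when $\ell=2$.

Thus in any rational solution of \eqref{eq:rob}, $z$ is integral at every prime
dividing $N$. If also $z\in\frac1N\Z$, then $z\in\Z$. So a solution of the
system in $\frac1N\Z$ forces $w\in W$.

Conversely, for $z\in\Z$ the criterion represents $e_1^3+(e_1z)^6$ over $\Q$.
Writing a common denominator as $1+y_1^2+\cdots+y_4^2$ gives an integer solution
of \eqref{eq:rob}.
\end{proof}

We will store the unknowns of \eqref{eq:system} in a form $g$ by means of the
linear map
\[ \ev:\cF_d\longrightarrow\Q^{2\nu},\qquad
\ev(g):=\bigl(G(i),G'(i)\bigr)_{1\leq i\leq\nu}. \]
The next lemma shows that the conditions accessible through lemma
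\ref{lemma:values} can impose an arbitrary linear system on $\ev(g)$. Each
linear equation is enforced by one set of concurrent lines.

\begin{lemma}
\label{lemma:stars}
Let $V\subseteq\Q^{2\nu}$ be a linear subspace. There exist
\begin{itemize}
\item an integer $d$, and $\rho\in\Q[t]$ with $\rho(i)\neq0$ for
$1\leq i\leq\nu$,
\item a finite set $\Sigma$ of positive integers, and
\item for each $s\in\Sigma$, a line $\ell_s$ of slope $s$ and a polynomial
$\psi_s$ of degree exactly $d$,
\end{itemize}
such that $\ev(\cE)=V$, where
\[ \cE:=\{g\in\cF_d \;\mid\; \rho\text{ divides }G,\text{ and }
g\circ\ell_s\in\Q\psi_s\text{ for all }s\in\Sigma\}. \]
\end{lemma}

\begin{proof}
Identify $\Q^{2\nu}$ with the polynomials $\eta$ of degree less than $2\nu$,
through $\eta\mapsto(\eta(i),\eta'(i))_i$. Let $V$ be cut out by $J\geq1$ linear
equations. Choose disjoint sets $\Sigma_1,\ldots,\Sigma_J$, each consisting of
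$2\nu$ integers greater than $\nu$, and let $\Sigma$ be their union. By Lagrange
interpolation, the $j$th equation can be written as
\begin{equation}
\label{eq:lin}
\sum_{s\in\Sigma_j}\lambda_s\eta(s)=0\qquad(\lambda_s\in\Q).
\end{equation}
Put $d:=2\nu J+4\nu-1$, and define
\begin{gather*}
B_j(t):=\prod_{s\in\Sigma_j}(t-s),\qquad B:=\prod_jB_j,\\
C_j(a,b):=\prod_{s\in\Sigma_j}\bigl(b-j-s(a-1)\bigr),\qquad C:=\prod_jC_j.
\end{gather*}
For $s\in\Sigma_j$, let $\ell_s$ be the line of slope $s$ with
$(a_0,b_0)=(1,j)$, and put
\[ \psi_s:=\theta^{2\nu-2}\cdot\bigl(a^{4\nu+1}C/C_j\bigr)\circ\ell_s. \]
The slopes are distinct, so $\psi_s$ has degree $d$ and leading coefficient
$B'(s)/B_j'(s)$. Finally, let $\rho$ be the monic polynomial of degree
$2\nu J+2\nu=d-2\nu+1$ with
\[ \rho(s)=\lambda_sB'(s)\quad(s\in\Sigma),\qquad
\rho\equiv1\pmod{(t-i)^2}\quad(1\leq i\leq\nu). \]
If $G=\rho\eta$, then $\deg\eta<2\nu$, the vector $\ev(g)$ corresponds to
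$\eta$, and \eqref{eq:lin} becomes
\begin{equation}
\label{eq:res}
\sum_{s\in\Sigma_j}\frac{G(s)}{B'(s)}=0.
\end{equation}

Let $g\in\cE$, and write $g\circ\ell_s=\sigma_s\psi_s$. Comparing coefficients
of $\theta^d$ gives $G(s)/B'(s)=\sigma_s/B_j'(s)$ for $s\in\Sigma_j$. The
rational function $g/(a^{4\nu+1}C/C_j)$ is regular at $(1,j)$, and it restricts
to $\sigma_s\theta^{2\nu-2}$ on $\ell_s$. Its Taylor term of degree $2\nu-2$ at
$(1,j)$ is therefore a binary form with value $\sigma_s$ at $(1,s)$. So the
$2\nu$ numbers $\sigma_s$ are values of a polynomial in $s$ of degree at most
$2\nu-2$. This implies $\sum_{s\in\Sigma_j}\sigma_s/B'_j(s)=0$, which is
\eqref{eq:res}. Hence $\ev(g)\in V$.

Conversely, let $\eta\in V$, and expand in partial fractions:
\[ \frac{\rho\eta}{B}=K_0+\sum_{j=1}^J\frac{K_j}{B_j},\qquad
\deg K_0\leq4\nu-1,\quad \deg K_j\leq2\nu-1. \]
The coefficient of $t^{2\nu-1}$ in $K_j$ is the sum of the residues at
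$\Sigma_j$, which vanishes by \eqref{eq:lin}. Hence
\[ g:=a^{4\nu-1}K_0\Bigl(\frac ba\Bigr)\,C
+a^{4\nu+1}\sum_{j=1}^J(a-1)^{2\nu-2}K_j\Bigl(\frac{b-j}{a-1}\Bigr)\frac{C}{C_j} \]
is a polynomial of degree at most $d$. Its top-degree part gives $G=\rho\eta$.
For $s\in\Sigma_j$, only the $j$th summand survives on $\ell_s$, so
$g\circ\ell_s=K_j(s)\psi_s$. Thus $g\in\cE$, and $\ev(g)$ corresponds to $\eta$.
\end{proof}

\section{The Proof of Main Theorem 1}

\noindent
{\bf Step I: The constants.}
Given $W$, take $\nu$ and $V$ from lemma \ref{lemma:normal}. Then take
$d,\rho,\ell_s,\psi_s,\cE$ from lemma \ref{lemma:stars}, and put $m:=2d+2$. By
theorem \ref{thm:lead}, $\cE\cap\Lambda_d$ is a lattice of full rank in $\cE$.
Its image under $\ev$ is therefore a lattice of full rank in $V$. So there are
positive integers $M$ and $N$ with
\begin{equation}
\label{eq:sandwich}
V\cap\Z^{2\nu}\ \subseteq\ \tfrac1M\ev(\cE\cap\Lambda_d)\ \subseteq\
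V\cap\tfrac1N\Z^{2\nu}.
\end{equation}
Choose $e_1,e_2,e_3$ for this $N$, and put
$(w_1,\ldots,w_5):=(w,1,e_1,e_2,e_3)$.

\medskip\noindent
{\bf Step II: The surface.}
Let $\varphi_s$ be the polynomial attached to $(\ell_s,\psi_s)$ by lemma
\ref{lemma:values}(1). Choose integers $t_s$ so that the polynomials
\[ \varphi_s(t-t_s)\quad(s\in\Sigma),\qquad \kappa(t)\rho(t),\qquad
t-i\quad(1\leq i\leq\nu) \]
are pairwise coprime, and let $f_0$ be their product. By the Chinese Remainder
Theorem, choose $p,q,r\in\Q[t]$ with
\begin{align*}
(p,q,r)&\equiv\ell_s(t-t_s)&&\text{modulo }\varphi_s(t-t_s),
\text{ for each }s\in\Sigma,\\
(p,q,r)&\equiv(1,t,-1-t)&&\text{modulo }\kappa\rho\textstyle\prod_{i=1}^\nu(t-i).
\end{align*}
Adding multiples of $f_0$, we can arrange the first three inequalities in
\eqref{eq:degs}. Let $f$ be a positive integer times a power of $f_0$, chosen so
that the last inequality holds and $fpq,fqr,fpr\in\Z[t]$. Then $\Gamma$
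preserves $\Z[t]^3$.

These choices define $\cS$ and $h=(f^2pqr)^{d+1}$. Substituting $o+hU$ into the
equation of $\cS$ and dividing by $h$, we get
\begin{multline}
\label{eq:cubic}
T(U)+h\bigl(pU_1^2+qU_2^2+rU_3^2\bigr)\\
=fpqr\,h\bigl(U_1U_2+U_1U_3+U_2U_3+hU_1U_2U_3\bigr),
\end{multline}
where $T$ is the linear form
\[ T(U):=(2p-fpqr)U_1+(2q-fpqr)U_2+(2r-fpqr)U_3. \]

\medskip\noindent
{\bf Step III: The congruences.}
For $1\leq i\leq\nu$ we have $\kappa(i)\neq0$. So lemma \ref{lemma:values}(2)
gives nonzero linear forms $\mu_i,\mu_i'$ on $\Q^3$ such that, for all
$g\in\cF_d$,
\[ \mu_i\bigl(\alpha_g(1,i,-1-i)\bigr)=G(i),\qquad
\mu_i'\bigl(\alpha_g(1,i,-1-i)\bigr)=G'(i). \]
Let $n_i:=1+\ord_{t=i}h$. We impose the following {\bf linear} congruences on
$U$:
\begin{align}
qU_2-s\,pU_1&\equiv0&&\bmod\varphi_s(t-t_s)&&(s\in\Sigma),\tag{C1}\\
qU_2-t\,pU_1&\equiv0&&\bmod\kappa\rho,\tag{C2}\\
\mu_i(U)&\equiv Mw_i&&\bmod(t-i)&&(1\leq i\leq5),\tag{C3}\\
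T(U)&\equiv(2d+3)^2\kappa(i)Mh\,\mu_i'(U)&&\bmod(t-i)^{n_i}&&(6\leq i\leq\nu).
\tag{C4}
\end{align}

Let $k$ be any field of characteristic zero, and let $U\in k[t]^3$ satisfy
\eqref{eq:cubic}. By lemma \ref{lemma:read} and theorem \ref{thm:lead}, we have
$o+hU=\gamma(o)$ with $\gamma\in\Gamma_m$. Also $\gamma^{[m]}=LH_g$ with
$g\in\Lambda_d$, and $U\equiv\alpha_g(p,q,r)\pmod f$. Since $f_0\mid f$, lemma
\ref{lemma:values} translates the first three congruences:
\begin{itemize}
\item (C1) says that $g\circ\ell_s\in\Q\psi_s$ for all $s\in\Sigma$.
\item (C2) says that $\kappa\rho\mid\kappa G$, that is, $\rho\mid G$.
\item (C3) says that $G(i)=Mw_i$ for $1\leq i\leq5$.
\end{itemize}
For (C4), equation \eqref{eq:cubic} shows that $T(U)/h$ is a polynomial
congruent to $-(pU_1^2+qU_2^2+rU_3^2)$ modulo $f$. By lemma
\ref{lemma:values}(2), its value at $t=i$ is $(2d+3)^2\kappa(i)G(i)^2$.
Therefore:
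\begin{itemize}
\item (C4) says that $G(i)^2=MG'(i)$ for $6\leq i\leq\nu$.
\end{itemize}
In summary, $U$ satisfies (C1)--(C4) iff $g\in\cE$ and $\frac1M\ev(g)$ solves
the system \eqref{eq:system}.

Suppose some $U\in k[t]^3$ satisfies \eqref{eq:cubic} and (C1)--(C4). By
\eqref{eq:sandwich}, the system \eqref{eq:system} then has a solution in
$\frac1N\Z$. So $w\in W$.

Conversely, suppose $w\in W$, and take an integer solution of
\eqref{eq:system}. By \eqref{eq:sandwich} it equals $\frac1M\ev(g)$ for some
$g\in\cE\cap\Lambda_d$. Choose $\gamma\in\Gamma_m$ with $\gamma^{[m]}=LH_g$.
Then $U:=(\gamma(o)-o)/h$ lies in $\Q[t]^3$ and satisfies \eqref{eq:cubic} and
(C1)--(C4). Moreover $hU\in\Z[t]^3$.

\medskip\noindent
{\bf Step IV: Absorbing the congruences.}
The moduli in (C1)--(C4) are pairwise coprime, and only (C3) is inhomogeneous.
By the Chinese Remainder Theorem there are $U^{(0)},U^{(1)}\in\Q[t]^3$ such that
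$U^{(0)}+wU^{(1)}$ satisfies (C1)--(C4) for every $w\in\Z$. The solutions of the
associated homogeneous congruences form a submodule $\cL\subseteq\Q[t]^3$ of
finite codimension. So $\cL$ is free of rank three. Let the columns of the
matrix $E$ be a basis of $\cL$.

For every field $k$ of characteristic zero, the solutions of (C1)--(C4) in
$k[t]^3$ are then exactly the vectors
\begin{equation}
\label{eq:subst}
U=U^{(0)}+wU^{(1)}+Eu,\qquad u=(u_1,u_2,u_3)\in k[t]^3.
\end{equation}

For the solutions constructed at the end of Step III, we have $u\in\Q[t]^3$, and
we claim that the denominators of $u$ are bounded. Write $(hE)^{-1}=E'/\Delta$,
where $E'$ is a matrix over $\Q[t]$ and $\Delta\in\Z[t]$ is primitive. Then
\[ \Delta u=E'\bigl(hU-hU^{(0)}-whU^{(1)}\bigr). \]
Since $hU\in\Z[t]^3$ and $w\in\Z$, the right side lies in $\frac1{N'}\Z[t]^3$
for an integer $N'$ independent of $w$ and $U$. By Gauss's Lemma, so does $u$.
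Replacing $E$ by $E/N'$, we may assume that these solutions have $u\in\Z[t]^3$.

Now substitute \eqref{eq:subst} into \eqref{eq:cubic}, move all terms to one
side, and multiply by an integer to clear denominators. Call the result $F$.
The substitution is affine in $(w,u)$ and $\det E\neq0$. So $F$ is cubic, and
each surface $F(w,\cdot)=0$ is affinely equivalent to $\cS$ over $\Q(t)$.

We have shown that (1) implies (2), and that (3) implies (1). Trivially (2)
implies (3). Finally, if $R$ is an integral domain of characteristic zero with
fraction field $k$, then $\Z[t]\subseteq R[t]\subseteq k[t]$. Taking $W$
non-recursive proves that $\htp_{R[t]}(3,3)$ is undecidable. \qed

\section{Deciding Curves and Quadrics}

We now prove Main Theorem 2. Undecidability for $n,\delta\geq3$ follows from
Main Theorem 1, so two algorithms remain to be given.

Put $k:=\bQ$ and $K:=k(t)$. The solutions of degree below a given bound are the
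zeros of a finite system of polynomials over $k$. So their existence is
decidable, and an equation is solvable in $\C[t]$ iff it is solvable in $k[t]$.

\subsection{Two Unknowns}
Factoring over $K$, we may assume that $F(x,y)$ is irreducible. If it is not
absolutely irreducible, all its $K$-points are singular. The singular points
form a finite computable set, which we test directly. So assume that $F$ is
absolutely irreducible, and consider its nonsingular points. Let $\mathfrak g$
and $n_\infty\geq1$ be as in section 1.1.

\medskip\noindent
{\bf Case I: $\boldsymbol{2\mathfrak g-2+n_\infty>0}$.}
The Effective Siegel--Mordell Theorem bounds the degrees of all solutions.

\medskip\noindent
{\bf Case II: $\boldsymbol{\mathfrak g=0}$, $\boldsymbol{n_\infty=1}$.}
The normalization has a coordinate $\theta$ with $x,y\in K[\theta]$, and
$\theta$ is integral over $K[x,y]$. So we can compute a nonzero
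$\Delta\in k[t]$ with $\Delta\theta\in k[t]$ at every solution. The integrality
of $x$ and $y$ depends only on $\Delta\theta$ modulo a computable nonzero
polynomial. Hence, if there is a solution, there is one of computably bounded
degree.

\medskip\noindent
{\bf Case III: $\boldsymbol{\mathfrak g=0}$, $\boldsymbol{n_\infty=2}$.}
By Tsen's theorem the smooth projective model is $\mathbb P^1_K$. Let $K'$ be
the field of definition of the two points at infinity, so that $[K':K]\leq2$.
There is a coordinate $\theta$ with $x,y\in K'[\theta,\theta^{-1}]$, for which
the $K$-points of the affine normalization correspond to the elements
$\theta\in K^\times$ if $K'=K$, and to the elements $\theta\in K'$ of norm one
otherwise.

Both $\theta$ and $\theta^{-1}$ are integral over $K'[x,y]$. So, at a solution,
the part of the divisor of $\theta$ lying over finite values of $t$ belongs to a
finite computable set. If $K'$ has one place over $t=\infty$, this bounds the
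degrees of $x$ and $y$.

Otherwise there are two such places, $\infty_+$ and $\infty_-$. The divisor of
$\theta$ is then $\mathfrak d+j\mathfrak e$, where
$\mathfrak e=\infty_+-\infty_-$, $j\in\Z$, and $\mathfrak d$ lies in a finite
computable set of divisors of degree zero. We can decide whether $\mathfrak e$
is torsion in the Jacobian of $K'$, and find its order if so \cite{risch}. If it
is not torsion, the canonical height satisfies
$j^2\hat h(\mathfrak e)=\hat h(\mathfrak d)$. Canonical heights can be
approximated to any precision, so this bounds $j$, and hence the degrees of $x$
and $y$.

If $\mathfrak e$ is torsion, we can compute a norm one element $\varepsilon$
whose divisor is a nonzero multiple of $\mathfrak e$. All candidates then have
the form $\theta_0\varepsilon^j$, where $j\in\Z$ and $\theta_0$ lies in a finite
computable set of norm one elements. Integrality of $x$ and $y$ amounts to the
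vanishing of finitely many Laurent coefficients, at finitely many finite places.
Each such coefficient has the form $\Phi(j,\lambda^j)$. Here
$\lambda\in k^\times$ is the value of $\varepsilon$ at the place, and
$\Phi\in k[j,z,z^{-1}]$ is computable.

If $\lambda$ is a root of unity, $\Phi(j,\lambda^j)$ is a polynomial in $j$ on
each residue class modulo the order of $\lambda$. If not, and $\Phi\neq0$, then
$\Phi(j,\lambda^j)=0$ forces either $\Phi(j,z)\equiv0$ or
\[ |j|\,\mathrm{height}(\lambda)\leq c_0\log(|j|+2) \]
for a computable constant $c_0$. In every case the zero set is a computable
finite union of points and arithmetic progressions. So we can decide whether
these sets have a common element. \qed

\subsection{Degree at Most Two}
After an invertible affine substitution over $K$, a nonconstant equation of
degree at most two takes one of the forms
\[ \text{(i)}\ \ y_{l+1}=Q(y_1,\ldots,y_l),\qquad\qquad
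\text{(ii)}\ \ Q(y_1,\ldots,y_l)=c_0, \]
where $Q$ is a nondegenerate quadratic form and $c_0\in K$. Project away the
variables that do not occur. The remaining variables range over a coset of a
free $k[t]$-module of full rank. In case (ii) with $l\leq2$, choosing a basis of
this module reduces the problem to section 6.1.

In the other cases we claim that the original equation is solvable in $k[t]$ if
it is solvable modulo every nonzero polynomial. This gives an algorithm: search
in parallel for a solution, and for a modulus modulo which there is none.

In case (ii) with $l\geq3$, Tsen's theorem lets us take
$Q=y_1y_2+Q_1(y_3,\ldots,y_l)$ with $Q_1$ diagonal. Choose a nonzero
$\Delta\in k[t]$ such that, after inverting $\Delta$, the coset becomes the
standard free module, all coefficients become integral, and the diagonal
coefficients of $Q_1$ become units. By Greenberg's Theorem there is a local
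solution at each root of $\Delta$. It suffices to approximate these local
solutions by one solution over $k[t,1/\Delta]$.

In case (i), approximate $y_1,\ldots,y_l$ and solve for $y_{l+1}$.

In case (ii), first move each local solution slightly so that $y_1\neq0$. At a
smooth point this is possible because the quadric is absolutely irreducible. At
the vertex of a cone, move along the $y_1$-axis. Approximate $y_1$ by an element
of $k[t,1/\Delta]$ whose zeros away from the roots of $\Delta$ are simple. Then
approximate $y_3,\ldots,y_l$, requiring also that $Q_1=c_0$ at each of these
zeros. This is possible by the Chinese Remainder Theorem, since $k$ is
algebraically closed. Now $y_2:=(c_0-Q_1)/y_1$ lies in $k[t,1/\Delta]$ and is
close to its local values. This proves the claim, and Main Theorem 2. \qed

\section{Conclusion}

Over $\C[t]$, the table of decidable pairs (number of unknowns, degree) is now
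complete, and its unique minimal undecidable entry is $(3,3)$. Over $\Z[t]$ the
same entry is undecidable. There the case of two unknowns contains $\htp_\Z(2)$,
and we have not addressed it.

Our proof uses the variable $t$ in one essential way. The residue fields of
$\Q[t]$ have characteristic zero, so a congruence modulo $t-i$ can read an
integer exactly. Over $\Z$ the descent of lemma \ref{lemma:descent} has a
classical counterpart, but $\Gamma$ acts modulo any fixed integer through a
finite group. The corresponding congruence problem for one orbit is then a
finite computation. So the conjecture that $\htp_\N(3)$ is undecidable needs a
different mechanism. The same obstacle arises over $\mathbb F_q[t]$, which may
be a useful intermediate case.

Lemma \ref{lemma:descent} also uses the fact that $k[t]$ has only one place at
infinity. We expect this restriction to be unnecessary.

\begin{conj}
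Let $A$ be the coordinate ring of an irreducible affine curve over $\bQ$. Then
no algorithm decides whether a cubic equation in three unknowns, with
coefficients in $A$, has a solution in $A$.
\end{conj}

\end{document}
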